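\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\Fbar}{\overline{\bF}}
\newcommand{\Zhat}{\hat{\bZ}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
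\newcommand{\fm}{\mathfrak m}
\newcommand{\rH}{\mathrm H}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cer}{Cer}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\li}{li}

\title[Ceresa cycles of Fermat quotients]{Ceresa cycles, cyclotomic units, and hyperellipticity of Fermat quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let~$C$ be a Fermat quotient, that is, a cyclic cover of the projective line branched over three points. We consider the problem of deciding when the Ceresa cycle of~$C$ is torsion, and solve it for all covers of degree prime to~$6$: the cycle is torsion modulo algebraic equivalence if and only if~$C$ is hyperelliptic. The proof assembles the Johnson homomorphisms of all Fermat quotients into one $p$-adic measure, whose boundary values we express through cyclotomic units. Non-vanishing is then checked modulo a prime dividing the degree, by arguments which apply to all such primes at once.
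\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let~$C$ be a smooth projective curve of genus~$\geq2$ over~$\Qbar$ with Jacobian~$J$. A point~$e$ of~$C$ determines an embedding of~$C$ in~$J$, and hence the \emph{Ceresa cycle}
\begin{equation}
\Cer(C) = [C]-(-1)_*[C] \,.
\end{equation}
This $1$-cycle is homologically trivial, and its class modulo algebraic equivalence does not depend on~$e$. The class vanishes if~$C$ is hyperelliptic, whereas Ceresa showed that it has infinite order for a very general complex curve of genus~$\geq3$ \cite{ceresa}. Deciding what happens for a given curve is much harder, and the traditional test cases are the following.

\begin{defn}
Let~$N$ be a positive integer and let~$a,b,c$ be integers with $a+b+c=0$ and $\gcd(a,b,N)=1$. The \emph{Fermat quotient}~$C^N_{a,b}$ of \emph{degree}~$N$ is the smooth projective curve with affine equation
\[
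v^N = t^a(1-t)^b \,.
\]
\end{defn}

These are exactly the cyclic covers of~$\bP^1$ which are unramified outside $\{0,1,\infty\}$. They have no moduli, so variational arguments say nothing about them, and they do not all behave like a general curve. Beauville and Schoen found a non-hyperelliptic Fermat quotient of degree~$9$ whose Ceresa cycle is torsion modulo algebraic equivalence \cite{beauville,beauville-schoen}. Lilienfeldt and Shnidman searched for more, and found examples of degrees~$12$ and~$15$ whose Ceresa cycles have torsion Abel--Jacobi image \cite{lilienfeldt-shnidman}; see also \cite{laga-shnidman}. This leaves the following question.

\begin{question}\label{question}
Which Fermat quotients have torsion Ceresa cycle?
\end{question}

Results in the direction of non-vanishing go back to Harris and Bloch, who showed that the Ceresa cycle of the Fermat quartic is non-zero, respectively of infinite order, modulo algebraic equivalence \cite{harris,bloch}. Kimura proved the latter statement for the Klein quartic~$C^7_{1,2}$ \cite{kimura}. Otsubo and Tadokoro gave hypergeometric criteria for Fermat curves and for some of their quotients \cite{otsubo,tadokoro}, by which non-triviality, though not infinite order, can be verified numerically one curve at a time. Modulo \emph{rational} equivalence, infinite order was proved by Eskandari and Murty for Fermat curves whose degree has a prime factor~$>7$ \cite{eskandari-murty}, and by Nemoto for certain Fermat quotients \cite{nemoto}. Most recently, Shnidman and Sweeting have obtained many curves whose Ceresa cycle has infinite order modulo algebraic equivalence by means of the tropical Ceresa class of a semistable reduction \cite{shnidman-sweeting-1,shnidman-sweeting-2}. The Jacobians of Fermat quotients, however, have complex multiplication and so never degenerate.

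Our main result answers Question~\ref{question} in every degree prime to~$6$.

\begin{thmABC}\label{thm:main}
Suppose that~$N$ is prime to~$6$ and divides none of~$a,b,c$. Then the following are equivalent:
\begin{enumerate}
\item the Ceresa cycle of~$C^N_{a,b}$ is torsion modulo algebraic equivalence;
\item $C^N_{a,b}$ is hyperelliptic;
\item two of~$a,b,c$ are congruent modulo~$N$.
\end{enumerate}
\end{thmABC}

(If~$N$ divides one of~$a,b,c$, then the curve is rational.) Under a finite morphism of curves, the Ceresa cycle pushes forward to a positive multiple of the Ceresa cycle. So we also obtain a statement in arbitrary degree.

\begin{thmABC}\label{thm:any_degree}
Let~$N$ be any positive integer and let~$N'$ be its largest divisor prime to~$6$. If~$N'$ divides none of $a$, $b$, $c$, $a-b$, $b-c$, $c-a$, then the Ceresa cycle of~$C^N_{a,b}$, and of every curve dominating it, has infinite order modulo algebraic equivalence.
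\end{thmABC}

\begin{rem}
As far as we know, Theorem~\ref{thm:main} is new already for prime~$N$ and with rational in place of algebraic equivalence. The example of Beauville and Schoen shows that some condition on the degree is necessary. We do not complete the classification when~$N$ is divisible by~$2$ or~$3$: there the question remains open for the non-hyperelliptic curves which fail the hypothesis of Theorem~\ref{thm:any_degree}, apart from cases treated in the works above.
\end{rem}

\subsection{The Ceresa measure}

Our argument evaluates no periods. By a theorem of Hain and Matsumoto \cite{hain-matsumoto}, the $p$-adic Abel--Jacobi class of~$\Cer(C)$ can be detected by a single Galois element which acts trivially on the homology of~$C$ but not on its fundamental group. Any commutator in $\Gal(\Qbar/\bQ^{\ab})$ acts trivially on the homology of \emph{all} Fermat quotients. Such commutators were used by Ihara to exhibit Tate twists of even degree in the Galois action on the fundamental group of $\bP^1\smallsetminus\{0,1,\infty\}$ \cite{ihara:even}. We attach to one of them a $p$-adic measure~$A$, which is a function of two characters $\chi_1,\chi_2$ of that fundamental group, and establish three properties.
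\begin{itemize}
\item If $A(\chi_1,\chi_2)\neq0$ for two characters of suitable Hodge type belonging to~$C$, then $\Cer(C)$ has infinite order modulo algebraic equivalence.
\item $A$ vanishes on the three loci corresponding to hyperelliptic curves.
\item On two boundary loci, $A$ is an explicit determinant formed from Kummer classes of cyclotomic units.
\end{itemize}
For a character~$\chi$ of $p$-power order with local monodromies $X,Y,Z$, the last two properties force a factorisation
\[
A(\chi^{t_1},\chi^{t_2}) = (X-Y)(Y-Z)(Z-X)\cdot(\text{unit})
\]
for a suitable commutator, whenever $t_1$, $t_2$ and $-t_1-t_2$ are distinct modulo~$p$. Thus the hyperelliptic curves account for all the zeros. When the degree has two prime factors, we expand~$A$ around a character of order prime to~$p$ instead.

\begin{rem}
To show that the unit above really is a unit for every~$p\geq5$, we use the vanishing of two eigenspaces of the class group of~$\bQ(\mu_p)$, one of which is deduced from the theorem that $K_8(\bZ)=0$ \cite{K8}. Degrees divisible by~$5$ also use that $K_2(\bZ[\mu_5])=0$ \cite{zhang-xu}. The proofs of these two cited theorems are computer-assisted. Nothing else in this paper is.
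\end{rem}

\subsection{Overview of sections}

Section~\ref{sec:measure} constructs the measure~$A$ and relates it to Ceresa cycles. Its boundary values are computed in Section~\ref{sec:boundary}. Section~\ref{sec:units} supplies the non-vanishing statements modulo~$p$ for the cyclotomic classes which appear there, and Section~\ref{sec:determination} combines these ingredients to prove Theorem~\ref{thm:main}.

\section{Ceresa cycles, Johnson homomorphisms and Galois commutators}\label{sec:measure}

We fix a prime~$p\geq5$ and embeddings of~$\Qbar$ in~$\bC$ and in~$\Qbar_p$, and write $\zeta_n=e^{2\pi i/n}$. The maximal ideal of the ring of integers of~$\Qbar_p$ is denoted by~$\fm$. In a profinite group we write ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$, and commutator subgroups are understood to be closed.

Let~$\Pi$ be the profinite fundamental group of $\bP^1_{\Qbar}\smallsetminus\{0,1,\infty\}$, based at the unit tangent vector at~$0$. It is free on the standard loops~$x$ and~$y$ around~$0$ and~$1$, and $z=(xy)^{-1}$ is a loop around~$\infty$. We write $\Pi'\supset\Pi''$ for its first two derived subgroups and put $w=[x,y]$ and
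\[
G = \Gal(\Qbar/\bQ^{\ab}) \,.
\]
We use the following standard facts, for which see \cite{ihara:icm,ihara:beta}. The group $\Pi'/\Pi''$ is a free $\Zhat[[\Pi^{\ab}]]$-module with basis~$w$. For each $\sigma\in G$ there is a unique $f_\sigma\in\Pi'$ such that
\begin{equation}\label{eq:action}
\sigma(x)=x \,, \qquad \sigma(y)=f_\sigma yf_\sigma^{-1} \,,
\end{equation}
and $\sigma(z)$ is conjugate to~$z$. Uniqueness implies that $f_{\sigma\tau}=\sigma(f_\tau)f_\sigma$.

A \emph{character} will always be a character of finite order with values in~$\Qbar^\times$. If $T\cong\Zhat^n$, we regard elements of~$\bZ_p[[T]]$ as $\Qbar_p$-valued functions on the characters of~$T$. An element is determined by its values, and its values at two characters whose ratio has $p$-power order are congruent modulo~$\fm$. If~$g$ is a non-zero element of $\bZ^n\subset T$, then~$g-1$ is not a zero divisor in $\bZ_p[[T]]$ or in $\Zhat[[T]]$.

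\subsection{Characters and Hodge types}

The \emph{exponents} of a character~$\chi$ of~$\Pi$ are the numbers $\alpha,\beta,\gamma\in[0,1)$ such that~$\chi$ takes the values $e^{2\pi i\alpha},e^{2\pi i\beta},e^{2\pi i\gamma}$ on $x,y,z$.

\begin{defn}
A character~$\chi$ is \emph{admissible} if its exponents are all non-zero. Its \emph{sign} is then $\eps(\chi)=3-2(\alpha+\beta+\gamma)\in\{\pm1\}$; otherwise we put $\eps(\chi)=0$. A \emph{triple} is a tuple of characters $(\chi_1,\chi_2,\chi_3)$ with $\chi_1\chi_2\chi_3=1$. It is \emph{admissible} if each~$\chi_i$ is, and \emph{extremal} if in addition the three signs are equal.
\end{defn}

Fermat quotients correspond to finite cyclic groups~$\cX$ of characters of~$\Pi$: for~$C^N_{a,b}$, the group~$\cX$ is generated by the character with values $\zeta_N^a,\zeta_N^b,\zeta_N^c$. The group~$\Pi$ acts on $V=\rH_1(C(\bC),\bQ)$ through the group~$\mu_N$ of deck transformations. By the Chevalley--Weil formula,
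\[
V\otimes\Qbar = \bigoplus_{\chi\in\cX\text{ admissible}} V_\chi
\]
where each~$V_\chi$ is a line, and its Hodge type, $(-1,0)$ or $(0,-1)$, is determined by~$\eps(\chi)$.

For $g\in\{x,y,z\}$, let~$\cR_g$ be the group of characters with $\chi(g)=1$, and let~$\cH_g$ be the group of characters taking equal values on the two loops other than~$g$. If $\cX\subset\cR_g$ then~$C$ is rational. If $\cX\subset\cH_g$ then~$C$ is isomorphic to the curve $v^N=t(1-t)$, which is a double cover of the $v$-line. This gives the implications $(3)\Rightarrow(2)\Rightarrow(1)$ in Theorem~\ref{thm:main}.

\subsection{Construction of the measure}

Put $\Lambda=\bZ_p[[\Pi^{\ab}]]$ and $\Lambda_2=\bZ_p[[\Pi^{\ab}\times\Pi^{\ab}]]$. We write $X,Y,Z\in\Lambda$ for the images of $x,y,z$, and $X_i,Y_i,Z_i\in\Lambda_2$ for their images in the $i$th factor, $i=1,2$. We also put $X_3=(X_1X_2)^{-1}$, and likewise~$Y_3$ and~$Z_3$.

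Since~$\Pi'$ is a projective profinite group, the commutator map identifies $\Pi''/[\Pi'',\Pi']$ with the completed exterior square of $\Pi'/\Pi''$. So there is a continuous homomorphism $\nu\colon\Pi''\to\Lambda_2$ such that
\[
\nu([g_1,g_2]) = h_1\otimes h_2-h_2\otimes h_1
\]
whenever $g_i\in\Pi'$ has class~$h_iw$. Conjugation by $g\in\Pi$ multiplies~$\nu$ by $g\otimes g$.

For $\sigma\in G$, write $h_\sigma w$ for the class of~$f_\sigma$ in $\Pi'/\Pi''$. With $m=[f_\sigma,y]$ we have
\begin{equation}\label{eq:action_on_w}
\sigma(y)=my \,, \qquad \sigma(w)={}^xm\cdot w\cdot m^{-1} \,, \qquad \sigma(xy)={}^xm\cdot xy \,.
\end{equation}
Hence~$\sigma$ acts on $\Pi'/\Pi''$ as multiplication by
\begin{equation}\label{eq:beta}
B_\sigma = 1+(x-1)(1-y)h_\sigma \,,
\end{equation}
the adelic beta function of Ihara and Anderson. The map $\sigma\mapsto B_\sigma$ is a homomorphism to an abelian group.

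From now on we fix $\sigma,\tau\in G$ and put $\kappa=[\sigma,\tau]$. Then $B_\kappa=1$, so $h_\kappa=0$. In other words $f_\kappa\in\Pi''$, and~$\kappa$ acts trivially on $\Pi/\Pi''$.

\begin{lem}
The element $\nu(f_\kappa)$ is divisible by $Z_3-1$ in~$\Lambda_2$.
\end{lem}

\begin{proof}
Let $m=[f_\kappa,y]\in\Pi''$. Since $\kappa(xy)$ is conjugate to~$xy$, we have ${}^xm=[g,xy]$ for some~$g$. Multiplying~$g$ on the right by a power of~$xy$, we may assume that $g=g_0x^k$ with $g_0\in\Pi'$ and $k\in\Zhat$. If~$g_0$ has class~$h_0w$, then the class of $[g,xy]$ in $\Pi'/\Pi''$ is
\[
\Bigl(x\,\frac{x^k-1}{x-1}+(1-xy)h_0\Bigr)w \,,
\]
and this is zero. Applying the augmentation gives $k=0$, and then $h_0=0$. So $g\in\Pi''$, and applying~$\nu$ gives
\[
X_1X_2(1-Y_1Y_2)\,\nu(f_\kappa) = (1-Z_3)\,\nu(g) \,.
\]
We conclude because $1-Y_1Y_2$ is not a zero divisor in $\Lambda_2/(Z_3-1)\cong\bZ_p[[\Zhat^3]]$.
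\end{proof}

\begin{defn}
The \emph{Ceresa measure} of $(\sigma,\tau)$ is the element $A\in\Lambda_2$ such that $\nu(f_\kappa)=(Z_3-1)A$.
\end{defn}

By construction $A(\chi_2,\chi_1)=-A(\chi_1,\chi_2)$, and~\eqref{eq:action_on_w} gives
\begin{equation}\label{eq:kappa_w}
\nu(\kappa(w)w^{-1}) = (X_3^{-1}-1)(1-Y_3^{-1})(Z_3-1)\,A \,.
\end{equation}

\subsection{The Johnson homomorphism}

Let $C=C^N_{a,b}$ have character group~$\cX$, and let $\Pi_C\supset\Pi'$ be the common kernel of the characters in~$\cX$. The Puiseux series $v=t^{a/N}(1-t)^{b/N}$ has rational coefficients. It determines a rational point~$e$ of~$C$ above~$0$ and a Galois-equivariant surjection $\Pi_C\to\pi_1(C_{\Qbar},e)$.

Write $V_p=V\otimes\Qbar_p$ and let $\theta\in\bigwedge^2V_p$ be dual to the intersection form. After extension of scalars to~$\Qbar_p$, the first two graded pieces of the descending central series of $\pi_1(C_{\Qbar},e)$ are~$V_p$ and $\bigwedge^2V_p/\theta$. Since $\Pi''\subset[\Pi_C,\Pi_C]$, the element~$\kappa$ acts trivially on~$V_p$, and $g\mapsto\kappa(g)g^{-1}$ induces the \emph{Johnson homomorphism}
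\[
j_\kappa\colon V_p \to \textstyle\bigwedge^2V_p/\theta \,.
\]
It commutes with the deck transformations, because~$\kappa$ is trivial on $\Pi/\Pi''$.

Let $w_\chi\in V_\chi\otimes\Qbar_p$ be the $\chi$-component of the class of~$w$. As~$\Pi$ acts trivially on $\Pi_C/\Pi'$, the conjugates of~$w$ span~$V_p$. So $w_\chi\neq0$ for every admissible $\chi\in\cX$.

\begin{lem}\label{lem:johnson}
Let $(\chi_1,\chi_2,\chi_3)$ be an admissible triple in~$\cX$ with $A(\chi_1,\chi_2)\neq0$. Then $w_{\chi_1}\wedge w_{\chi_2}$ occurs with non-zero coefficient in $j_\kappa(w_{\chi_1\chi_2})$, and~$C$ is non-hyperelliptic of genus~$\geq3$.
\end{lem}

\begin{proof}
We have $\chi_1\neq\chi_2$ by antisymmetry, and $\chi_1\chi_2\neq1$ by admissibility. So the genus is at least~$2$, and $w_{\chi_1}\wedge w_{\chi_2}$ is a basis vector which does not occur in~$\theta$. Its coefficient in the class of any $g\in\Pi''$ is $\nu(g)(\chi_1,\chi_2)$, as one checks on commutators. By~\eqref{eq:kappa_w} and the admissibility of~$\chi_3$, its coefficient in~$j_\kappa(w)$ is non-zero. By equivariance, only the component $w_{\chi_1\chi_2}$ contributes to it.

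Suppose that~$C$ were hyperelliptic. The hyperelliptic involution is defined over~$\bQ$, so commutes with~$\kappa$ up to an inner automorphism of $\pi_1(C_{\Qbar},e)$. It acts as~$-1$ on~$V_p$, and so conjugating by it changes~$j_\kappa$ to~$-j_\kappa$. Hence $2j_\kappa$ is the Johnson homomorphism of an inner automorphism, which has the form $h\mapsto h_0\wedge h$. This contradicts the first assertion, since $\chi_1\chi_2$ differs from~$\chi_1$ and~$\chi_2$.
\end{proof}

\begin{cor}\label{cor:hyperelliptic}
For each $g\in\{x,y,z\}$, the measure~$A$ vanishes on $\cH_g\times\cH_g$. For instance, $A$ lies in the ideal $(X_1-Y_1,X_2-Y_2)$.
\end{cor}

\begin{proof}
The three cases are alike, so we take $g=z$. Two characters $\chi_1,\chi_2\in\cH_z$ generate a finite cyclic group, and the corresponding curve is a double cover of a line. By Lemma~\ref{lem:johnson}, either $A(\chi_1,\chi_2)=0$ or one of $\chi_1,\chi_2,\chi_1\chi_2$ is inadmissible. So $A\cdot\prod_{i=1}^3(X_i^2-1)$ is zero in the ring $\Lambda_2/(X_1-Y_1,X_2-Y_2)\cong\bZ_p[[\Zhat^2]]$, in which the factors $X_i^2-1$ are not zero divisors.
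\end{proof}

\subsection{Algebraic equivalence}

The link with algebraic cycles is the following theorem.

\begin{thm}[Hain--Matsumoto \cite{hain-matsumoto}]\label{thm:HM}
Let~$C$ be a curve of genus~$\geq3$ over a number field~$K$ with a $K$-rational point~$e$, and let
\[
\mathrm{aj} \in \rH^1\bigl(G_K,\textstyle\bigwedge^3V_p(-1)\bigr)
\]
be the $p$-adic Abel--Jacobi class of the Ceresa cycle based at~$e$. If $\kappa\in G_K$ acts trivially on~$V_p$, then contraction with the intersection form,
\[
\textstyle\bigwedge^3V_p(-1)\to\Hom(V_p,\bigwedge^2V_p/\theta) \,,
\]
sends the value $\mathrm{aj}(\kappa)$ to a non-zero scalar multiple of~$j_\kappa$.
\end{thm}

Here $\mathrm{aj}(\kappa)$ is the value at~$\kappa$ of any cocycle representing~$\mathrm{aj}$; coboundaries vanish at~$\kappa$. We pass to algebraic equivalence by a coniveau argument, as in \cite{bloch}.

\begin{prop}\label{prop:criterion}
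Let~$C$ be a Fermat quotient with character group~$\cX$. Suppose that for some~$p$, $\sigma$ and~$\tau$ there is an extremal triple in~$\cX$ with $A(\chi_1,\chi_2)\neq0$. Then $\Cer(C)$ has infinite order modulo algebraic equivalence.
\end{prop}

\begin{proof}
Take $K=\bQ(\mu_N)$, so that $\kappa\in G_K$ and the deck transformations are defined over~$K$. The intersection form pairs $V_{\chi_1\chi_2}$ only with~$V_{\chi_3}$. By Lemma~\ref{lem:johnson} and Theorem~\ref{thm:HM}, the vector $w_{\chi_1}\wedge w_{\chi_2}\wedge w_{\chi_3}$ is therefore non-zero and occurs in $\mathrm{aj}(\kappa)$.

View $\bigwedge^3V$ inside $V^{\otimes3}$. Let $W\subset V^{\otimes3}$ be the isotypic component for the $\bQ$-linear action of~$\mu_N^3$ in which the character $(\chi_1,\chi_2,\chi_3)$ occurs. This character has multiplicity one, so~$W$ is a simple $\bQ[\mu_N^3]$-module. The projection onto~$W$ is a morphism of Hodge structures, and is $G_K$-equivariant on $p$-adic realisations. By the above, the image~$\mathrm{aj}_W$ of~$\mathrm{aj}$ in $\rH^1(G_K,W\otimes\Qbar_p(-1))$ is non-zero. It stays non-zero over every finite extension of~$K$, by corestriction.

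Now suppose that $n\Cer(C)$ is algebraically trivial for some $n\geq1$. Then over some finite extension of~$K$ it is the image of a homologically trivial divisor on a smooth projective curve~$S$, possibly disconnected, under a correspondence~$\Gamma$. So $n\cdot\mathrm{aj}_W$ lies in the image of the map on Galois cohomology induced by
\begin{equation}\label{eq:correspondence}
\rH_1(S(\bC),\bQ) \xrightarrow{\Gamma_*} \textstyle\bigwedge^3V(-1) \to W(-1) \,.
\end{equation}
The image of~\eqref{eq:correspondence} lies in $W'(-1)$, where~$W'$ is the largest Hodge substructure of~$W$ having only the types $(-2,-1)$ and $(-1,-2)$. This is stable under~$\mu_N^3$. It is not all of~$W$, since the triple is extremal. So $W'=0$, whence $n\cdot\mathrm{aj}_W=0$, a contradiction.
\end{proof}

\section{Boundary values of the Ceresa measure}\label{sec:boundary}

We cannot compute all of~$A$. In this section we compute it on two loci of inadmissible triples, which will be enough thanks to the congruences satisfied by a measure.

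\subsection{The Kummer measure}

Let $\cN\supset\Pi'$ be the normal closure of~$y$ in~$\Pi$. Its abelianisation is a free $\Zhat[[\Pi/\cN]]$-module with basis~$y$, in which~$w$ has class $(x-1)y$. So~$f_\sigma$ has class $\phi_\sigma y$, where
\begin{equation}\label{eq:phi}
\phi_\sigma = (x-1)\,h_\sigma|_{y=1} \,.
\end{equation}
We regard~$\phi_\sigma$ as a function of one variable, by way of its image in $\bZ_p[[\Pi/\cN]]$. Note that $\phi_\sigma(1)=0$.

For $\eta\in(\bQ^{\ab})^\times$, write $[\eta]\colon G\to\bZ_p$ for its Kummer character. Then for every $n\geq1$ we have the well-known formula
\begin{equation}\label{eq:kummer}
\phi_\sigma(X) \equiv \pm\sum_{j=1}^{n-1}[1-\zeta_n^j](\sigma)\cdot(X^j-1) \pmod{X^n-1} \,,
\end{equation}
where the sign depends only on orientation conventions; see \cite{nakamura-wojtkowiak}. Indeed, on the cover with coordinate $r=t^{1/n}$, the loops $x^jyx^{-j}$ encircle the $n$th roots of unity. The winding number of~$f_\sigma$ around~$\zeta_n^{-j}$ is measured by its monodromy on the roots of the function $1-\zeta_n^jr$, and this function takes the values~$1$ and $1-\zeta_n^j$ at the two ends of the unit interval. Roots of unity have trivial Kummer character on~$G$, so
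\begin{equation}\label{eq:even}
\phi_\sigma(X^{-1})=\phi_\sigma(X) \,.
\end{equation}

\begin{thm}\label{thm:boundary}
There is an element $E(S,T)\in\bZ_p[[\Zhat^2]]$ such that
\begin{equation}\label{eq:determinant}
(S-1)(T-1)(ST-1)\,E(S,T) = \det\begin{pmatrix}1&\phi_\sigma(S)&\phi_\tau(S)\\1&\phi_\sigma(T)&\phi_\tau(T)\\1&\phi_\sigma(ST)&\phi_\tau(ST)\end{pmatrix} ,
\end{equation}
and we have:
\begin{enumerate}
\item\label{part:column} $A=-E(X_1,X_2)$ on the locus $Y_1=Y_2=1$;
\item\label{part:row} $A=E(X_2,Y_2)$ on the locus $X_1=Y_1=1$.
\end{enumerate}
\end{thm}

\subsection{Characters unramified at \texorpdfstring{$1$}{1}}

The first part is a version for measures of the depth-two commutator calculation in \cite{ihara:even}.

\begin{proof}[Proof of Theorem~\ref{thm:boundary}\eqref{part:column}]
As for~$\Pi'$, there is a homomorphism~$\nu'$ on $[\cN,\cN]$, trivial on $[\cN,[\cN,\cN]]$, which sends the commutator of elements with classes~$h_1y$ and~$h_2y$ to $h_1(X_1)h_2(X_2)-h_2(X_1)h_1(X_2)$. On~$\Pi''$ it equals $(X_1-1)(X_2-1)\,\nu|_{Y_1=Y_2=1}$. In particular
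\begin{equation}\label{eq:nu_prime}
\nu'(f_\kappa) = (X_1-1)(X_2-1)(X_1X_2-1)\,A|_{Y_1=Y_2=1} \,.
\end{equation}

Write $s_1,s_2,s_3$ and $t_1,t_2,t_3$ for the values of~$\phi_\sigma$ and~$\phi_\tau$ at $X_1,X_2,X_1X_2$. The element~$\sigma$ acts trivially on~$\cN^{\ab}$ and fixes~$x$. So $g\mapsto\nu'(\sigma(g)g^{-1})$ is a homomorphism on~$\cN^{\ab}$ which takes conjugation by~$x$ to multiplication by~$X_1X_2$. It sends~$y$ to $\nu'([f_\sigma,y])=s_1-s_2$, and hence sends~$f_\tau$ to $t_3(s_1-s_2)$. The same holds with~$\sigma$ and~$\tau$ exchanged.

Modulo $[\cN,[\cN,\cN]]$, the element~$\kappa$ acts trivially on~$\cN$ and~$f_\kappa$ is central. From $\sigma\tau=\kappa\tau\sigma$ we thus get
\[
f_\kappa \equiv f_{\sigma\tau}f_{\tau\sigma}^{-1} \equiv \bigl(\sigma(f_\tau)f_\tau^{-1}\bigr)\cdot[f_\tau,f_\sigma]\cdot\bigl(\tau(f_\sigma)f_\sigma^{-1}\bigr)^{-1} \,.
\]
Therefore
\[
\nu'(f_\kappa) = t_3(s_1-s_2)+(t_1s_2-s_1t_2)-s_3(t_1-t_2) \,,
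\]
which is minus the determinant in~\eqref{eq:determinant} at $(S,T)=(X_1,X_2)$. Comparing with~\eqref{eq:nu_prime} proves both the existence of~$E$ and the formula.
\end{proof}

\subsection{One trivial character}

For the second part we use Anderson's factorisation of the adelic beta function into gamma functions \cite{anderson}; see also \cite{ihara:beta}. We need only the following form of it: for $\sigma\in G$, the image of~$B_\sigma$ in~$\Lambda$ can be written as
\[
B_\sigma = \Gamma_1(X)\,\Gamma_2(Y)\,\Gamma_3(XY)
\]
with units $\Gamma_i\in W(\Fbar_p)[[\Zhat]]$. Let $D_X=X\,\partial/\partial X$ and $D_Y=Y\,\partial/\partial Y$ be the invariant derivations of~$\Lambda$, and let~$D$ be their analogue in one variable.

\begin{lem}\label{lem:digamma}
We have
\[
D_XB_\sigma/B_\sigma=\phi_\sigma(X)-\phi_\sigma(XY) \quad\text{and}\quad D_YB_\sigma/B_\sigma=\phi_\sigma(Y)-\phi_\sigma(XY) \,.
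\]
\end{lem}

\begin{proof}
With $\gamma_i=D\Gamma_i/\Gamma_i$, the two left-hand sides are $\gamma_1(X)+\gamma_3(XY)$ and $\gamma_2(Y)+\gamma_3(XY)$. By~\eqref{eq:beta}, the first vanishes at $Y=1$ and the second at $X=1$, so $\gamma_1=\gamma_2=-\gamma_3$. By~\eqref{eq:beta} and~\eqref{eq:phi}, the second equals $-\phi_\sigma(X)$ at $Y=1$. So $\gamma_3+\phi_\sigma$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}\eqref{part:row}]
Consider the non-commutative ring
\[
\tilde\Lambda = \bZ_p[[\Pi/[\Pi,\Pi']]]/(\hbar^2) \,, \qquad \hbar=w-1 \,.
\]
The element~$\hbar$ is central, $\tilde\Lambda/\hbar=\Lambda$, and $\hbar\tilde\Lambda$ is a free $\Lambda$-module with basis~$\hbar$. Checking on group elements, we find
\begin{equation}\label{eq:poisson}
PQ-QP = \hbar\,(D_XP\cdot D_YQ-D_YP\cdot D_XQ) \quad\text{for } P,Q\in\tilde\Lambda \,,
\end{equation}
where the derivatives are taken in~$\Lambda$.

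Let $\partial\colon\Pi\to\tilde\Lambda$ be the Fox derivative with respect to~$y$, so that $\partial(gh)=\partial g+g\,\partial h$, $\partial x=0$ and $\partial y=1$. Modulo~$\hbar$ we have $\partial w=X-1$. Put $\tilde B_\sigma=\partial(\sigma(y))$. Since~$G$ acts trivially on $\Pi/[\Pi,\Pi']$, we have $\partial(\sigma(g))=\partial g\cdot\tilde B_\sigma$ for all $g\in\Pi$. Taking $g=w$ shows that~$\tilde B_\sigma$ lifts~$B_\sigma$, and taking $g=\tau(y)$ shows that $\tilde B_{\sigma\tau}=\tilde B_\tau\tilde B_\sigma$. Hence $\tilde B_\tau\tilde B_\sigma=\tilde B_\sigma\tilde B_\tau\tilde B_\kappa$, and~\eqref{eq:poisson} and Lemma~\ref{lem:digamma} give
\begin{equation}\label{eq:B_kappa}
\tilde B_\kappa = 1-\hbar\,(X-1)(Y-1)(XY-1)\,E(X,Y) \,.
\end{equation}

On the other hand, if $g_i\in\Pi'$ has class~$h_iw$, then $g_i=1+h_i(1)\hbar$ in~$\tilde\Lambda$, where $h_i(1)$ is the augmentation of~$h_i$. So
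\[
\partial[g_1,g_2] = (1-g_2)\,\partial g_1+(g_1-1)\,\partial g_2 = \hbar\,(X-1)\bigl(h_1(1)h_2-h_2(1)h_1\bigr) \,.
\]
As~$\partial$ is additive on~$\Pi''$, it follows that $\partial m=\hbar\,(X-1)\,\nu(m)(1,\cdot)$ for every $m\in\Pi''$. We apply this to $m=[f_\kappa,y]$, for which $\kappa(y)=my$, and obtain
\[
\tilde B_\kappa = 1+\hbar\,(X-1)(1-Y)(XY-1)\,A(1,\cdot) \,.
\]
Comparison with~\eqref{eq:B_kappa} finishes the proof.
\end{proof}

\section{Non-vanishing of cyclotomic classes}\label{sec:units}

To use Theorem~\ref{thm:boundary}, we must choose~$\sigma$ and~$\tau$ so that certain minors formed from the Taylor coefficients of~$\phi_\sigma$ and~$\phi_\tau$ are non-zero modulo~$\fm$. Let~$q$ be either~$1$ or a prime~$\geq5$ different from~$p$. For $\xi\in\mu_q$ and $k\in\{0,1,2,4\}$, consider the homomorphism
\[
\phi^{(k)}(\xi)\colon G\to\Fbar_p \,, \qquad \sigma\mapsto(D^k\phi_\sigma)(\xi)\bmod\fm \,.
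\]
Two functions on~$G$ are linearly independent exactly when their values at some pair $(\sigma,\tau)$ form an invertible matrix. So what we need are statements of linear independence.

We apply~\eqref{eq:kummer} with $n=q$ for $k=0$, and with $n=pq$ for $k\geq1$. Up to non-zero constants independent of~$\xi$, this gives
\begin{equation}\label{eq:classes}
\phi^{(0)}(\xi)=\sum_{j=1}^{q-1}(\xi^j-1)\,[1-\zeta_q^j] \,, \qquad \phi^{(k)}(\xi)=\sum_{j=0}^{q-1}\xi^j\,[\eta_k(\zeta^j)] \quad(k\geq1) \,,
\end{equation}
where~$\zeta$ is a fixed generator of~$\mu_q$ and
\[
\eta_k(\rho) = \prod_{i=1}^{p-1}(1-\rho\,\zeta_p^i)^{i^k} \quad\text{for } \rho\in\mu_q \,.
\]

Let $F=\bQ(\mu_{pq})$, and let~$\omega$ be the Teichm\"uller character of $\Delta=\Gal(F/\bQ(\mu_q))$. The right-hand sides of~\eqref{eq:classes} define elements of $\Fbar_p\otimes F^\times$ in the $\omega^{-k}$-eigenspace. If an element of~$F^\times$ becomes a $p$th power in~$\bQ^{\ab}$, then its class lies in the $\omega$-eigenspace, by Kummer theory. As $p\geq5$, we have $\omega^{-k}\neq\omega$ for our values of~$k$. So linear relations among the $\phi^{(k)}(\xi)$ can be tested in $\Fbar_p\otimes F^\times$. This has two consequences.
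\begin{itemize}
\item Non-zero classes in different eigenspaces are linearly independent.
\item For each $s\in\bF_q^\times$, some element of $\Gal(F/\bQ(\mu_p))$ sends $\phi^{(k)}(\xi)$ to $\phi^{(k)}(\xi^s)$ for all~$\xi$. So linear relations are preserved by $\xi\mapsto\xi^s$.
\end{itemize}

We will twice use the following consequence of the theorem of Mazur and Wiles \cite{mazur-wiles}, formerly Gras's conjecture. Suppose that $p\nmid[F:\bQ]$, and let~$\vartheta$ be a non-trivial even character of $\Gal(F/\bQ)$. If the $\vartheta$-part of $\Cl(F)\otimes\bZ_p$ vanishes, then the cyclotomic units generate the $\vartheta$-part of $\cO_F^\times\otimes\bZ_p$, which is non-zero.

\subsection{Classes at the trivial character}

\begin{prop}\label{prop:soule}
The classes $\phi^{(2)}(1)$ and $\phi^{(4)}(1)$ are linearly independent.
\end{prop}

\begin{proof}
We take $q=1$. Since $\omega^{-2}\neq\omega^{-4}$, it suffices to show that $\eta_2(1)$ and $\eta_4(1)$ are not $p$th powers in~$\bQ(\mu_p)$. If $p=5$, then $\eta_4(1)$ equals~$5$ modulo fifth powers. In all other cases $\omega^{-k}\neq1$, and $\eta_k(1)$ generates the $\omega^{-k}$-part of the cyclotomic units modulo $p$th powers. So it is enough to know that the $\omega^{-2}$- and $\omega^{-4}$-parts of $\Cl(\bQ(\mu_p))\otimes\bZ_p$ vanish. The first is a theorem of Kurihara \cite{kurihara}. The second follows, by the argument given there, from the vanishing of~$K_8(\bZ)$ \cite{K8}.
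\end{proof}

\subsection{Classes of cyclotomic units}

From now on $q\geq5$, and~$\xi$ is a primitive $q$th root of unity. Put $\epsilon_1=\zeta_q+\zeta_q^{-1}$ and $\epsilon_2=\zeta_q^2+\zeta_q^{-2}$.

\begin{lem}\label{lem:heights}
The class of~$\epsilon_1$ in $F^\times/F^{\times p}$ is non-zero. If $q\geq7$, then the classes of~$\epsilon_1$ and~$\epsilon_2$ are linearly independent.
\end{lem}

\begin{proof}
The units~$\epsilon_1$ and~$\epsilon_2$ are conjugate. The mean square of their conjugates is less than~$2$, and $\log^+r\leq r^2/(2\exp(1))$ for all $r\geq0$. So their absolute logarithmic height is less than $\exp(-1)<0.37$. By a theorem of Schinzel \cite{schinzel}, a totally real unit other than~$\pm1$ has height at least $\frac12\log\frac{1+\sqrt5}2>0.24$. Moreover, an element of $\bQ(\epsilon_1)$ which is a $p$th power in~$F$ is one in~$\bQ(\epsilon_1)$, since $[F:\bQ(\epsilon_1)]$ is prime to~$p$. The first assertion follows.

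Let $q\geq7$. If~$\epsilon_1$ and $\epsilon_2=\epsilon_1^2-2$ were multiplicatively dependent, then comparing heights would give $\epsilon_1^2-2=\pm\epsilon_1^{\pm1}$. The solutions of these equations have degree~$\leq2$, while~$\epsilon_1$ has degree~$\geq3$. Now suppose that the two classes are linearly dependent. By Minkowski's theorem there are integers $i,j$ with $0<|i|+|j|\leq\sqrt{2p}$ such that $\epsilon_1^i\epsilon_2^j$ is the $p$th power of a totally real unit, which cannot be~$\pm1$. Then $0.24\,p<0.37\sqrt{2p}$, which is false for $p\geq5$.
\end{proof}

\begin{prop}\label{prop:weight_one}
\leavevmode
\begin{enumerate}
\item\label{part:nonzero} The classes $\phi^{(0)}(\xi)-\phi^{(0)}(\xi^2)$ and $\phi^{(0)}(\xi)$ are non-zero.
\item\label{part:triangle} If $q\geq7$, then there are $t_1,t_2,t_3\in\bF_q^\times$ with sum zero such that the three classes $\phi^{(0)}(\xi^{t_i})$ are affinely independent. Every non-zero multiple of $(t_1,t_2,t_3)$ has the same property.
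\end{enumerate}
\end{prop}

\begin{proof}
Put $P_t=\phi^{(0)}(\xi^t)$. By~\eqref{eq:classes}, the function $t\mapsto P_t$ on~$\bF_q$ is the Fourier transform of a function whose value at $j\neq0$ is $[1-\zeta_q^j]$.

If $P_1=P_2$, then $P_t=P_{2t}$ for all~$t$. By Fourier inversion, $[1-\zeta_q^j]=[1-\zeta_q^{2j}]$ for all $j\neq0$. Taking $j=2$ gives $[\epsilon_1]=0$, contrary to Lemma~\ref{lem:heights}. If $P_1=0$, then also $P_2=0$, which we have just excluded.

For the second part, Fourier inversion shows that the differences $P_t-P_{t'}$ with $t,t'\neq0$ span the same space as the differences $[1-\zeta_q^j]-[1-\zeta_q^{j'}]$. This space contains~$[\epsilon_1]$ and~$[\epsilon_2]$, so the points~$P_t$ with $t\neq0$ are not collinear. Let~$L$ be the line through~$P_1$ and~$P_2$. Since $P_{-t}=P_t$, we can colour each edge $\{i,j\}$ of the complete graph on~$\bF_q$ according to whether~$P_{i-j}$ equals~$P_1$, lies in $L\smallsetminus\{P_1\}$, or lies off~$L$. All three colours occur. As the colouring is invariant under translation and~$q$ is prime, each colour contains a Hamiltonian cycle.

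A theorem of Gallai \cite{gallai,gyarfas-simonyi} states that if an edge-coloured complete graph has no triangle with three different colours, then its vertices admit a partition into at least two parts such that at most two colours occur between different parts. This is impossible here, since each colour connects all the vertices. So some triangle has three different colours, and the differences of its vertices give the required $(t_1,t_2,t_3)$. The last assertion holds because linear relations are preserved by $\xi\mapsto\xi^s$.
\end{proof}

\subsection{Dilogarithmic classes}

For $k=1$ we reduce to a finite polylogarithm and count its zeros. The same device is applied to $p$-adic polylogarithms at roots of unity in \cite[\S5]{BKL}, on the basis of \cite{besser}. Here the reduction is provided by Kummer's logarithmic derivatives.

\begin{prop}\label{prop:weight_two}
Suppose that $q>p$ or $q=5$. Then $\phi^{(1)}(\xi)\neq0$. Consequently, $\phi^{(1)}(\xi)$ is linearly independent from each of the two classes in Proposition~\ref{prop:weight_one}\eqref{part:nonzero}.
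\end{prop}

\begin{proof}
Suppose that $\phi^{(1)}(\xi)=0$. Then the same holds for every primitive $q$th root of unity, and $\phi^{(1)}(1)=0$ by~\eqref{eq:even}. By Fourier inversion, $\eta_1(\rho)$ is a $p$th power in~$F$ for every $\rho\in\mu_q$.

Let $q>p$, and let $\cO=\bZ_p[\mu_q]\subset\Qbar_p$. A unit of $\cO[\zeta_p]$ can be written as $g(\zeta_p)$ with $g\in\cO[T]$, and the reduction of~$g$ modulo~$p$ is well-defined modulo $(T-1)^{p-1}$. So
\[
g(\zeta_p) \mapsto D^{p-3}(Dg/g)|_{T=1} \bmod p
\]
is a well-defined homomorphism $\cO[\zeta_p]^\times\to\Fbar_p$, and it kills $p$th powers. In characteristic~$p$ we have $T/(1-T)=(T+\dots+T^p)/(1-T^p)$, and therefore
\[
D^{p-3}\Bigl(\frac T{1-T}\Bigr) = \frac{\li_2(T)}{1-T^p} \,, \qquad\text{where}\quad \li_2(T)=\sum_{j=1}^{p-1}\frac{T^j}{j^2} \,.
\]
For $\rho\neq1$, the unit $\eta_1(\rho)$ is represented by $g=\prod_i(1-\rho T^i)^i$, and its image is
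\[
-\sum_{i=1}^{p-1}i^{p-1}\cdot\frac{\li_2(\rho)}{1-\rho^p} = \frac{\li_2(\rho)}{1-\rho^p} \,.
\]
So the polynomial $\li_2(T)/T$ of degree $p-2$ has $q-1$ distinct zeros in~$\Fbar_p$, which is absurd.

Now let $q=5$, so that $p\geq7$. By Tate's description of~$K_2$ \cite{tate}, the $\omega^{-1}$-part of $\Cl(\cO_F[1/p])/p$ embeds in $K_2(\bZ[\mu_5])/p$, and the latter group is trivial \cite{zhang-xu}. The primes above~$p$ are fixed by~$\Delta$, so the $\omega^{-1}$-part of $\Cl(F)\otimes\bZ_p$ vanishes too. Let~$\vartheta$ be the product of~$\omega^{-1}$ with a quartic character of conductor~$5$. It is even of conductor~$5p$, so the $\vartheta$-part of the cyclotomic units is generated by the projection of $1-\zeta_5\zeta_p$. Modulo $p$th powers, this is a non-zero multiple of the projection of~$\eta_1(\zeta_5)$. By the theorem of Mazur and Wiles, $\eta_1(\zeta_5)$ is not a $p$th power, again a contradiction.
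\end{proof}

\section{Determination of torsion Ceresa cycles}\label{sec:determination}

It remains to prove the implication $(1)\Rightarrow(3)$ in Theorem~\ref{thm:main}. We call a group of characters \emph{special} if it is contained in one of the six groups~$\cR_g$ and~$\cH_g$. What we have to show is that $\Cer(C)$ has infinite order modulo algebraic equivalence whenever the character group~$\cX$ has order prime to~$6$ and is not special. We proceed in three steps.
\begin{enumerate}
\item We reduce to the case that the order of~$\cX$ is a prime power or a product of two primes.
\item We count the extremal triples in a congruence class.
\item In each of the two cases, we choose $p$, $\sigma$ and~$\tau$ so that~$A$ is non-zero at one of these triples, and apply Proposition~\ref{prop:criterion}.
\end{enumerate}
Permuting the points $0,1,\infty$ does not change the isomorphism class of~$C$, and we will do so freely.

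\subsection{Minimal quotients}

Subgroups of~$\cX$ correspond to quotients of~$C$, and it suffices to prove our claim for one of these. So we may assume that~$\cX$ is \emph{minimal}, meaning that all its proper subgroups are special.

\begin{lem}
The order of a minimal~$\cX$ is either a prime power or a product of two distinct primes.
\end{lem}

\begin{proof}
Any two of the six groups~$\cR_g$ and~$\cH_g$ meet in a group of order at most~$3$. So a non-trivial special group of order prime to~$6$ lies in exactly one of them. Suppose that the order of~$\cX$ is not a prime power. Then its Sylow subgroups are special, and two of them lie in different groups of the six. Their subgroups of prime order together generate a group which is not special, and which must therefore be~$\cX$.
\end{proof}

\subsection{Extremal triples}

\begin{lem}\label{lem:count}
Let~$u$ be an admissible character of prime order $p\geq5$ and let $(\psi_1,\psi_2,\psi_3)$ be a triple. Let~$n$ be the number of extremal triples of the form
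\[
(\psi_1u^{k_1},\psi_2u^{k_2},\psi_3u^{k_3}) \,, \qquad k_i\in\bF_p \,,\quad k_1+k_2+k_3=0 \,.
\]
\begin{enumerate}
\item\label{part:exact} If $\psi_1=1$, and either $\psi_2=1$ or~$\psi_2^p$ is admissible, then $n=(p^2-1)/4$.
\item\label{part:positive} Suppose that the~$\psi_i$ are inadmissible and of order prime to~$p$. Then $n>0$, unless $p=5$ and the function $k\mapsto\eps(\psi_1u^k)$ is even.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\eps_i(k)=\eps(\psi_iu^k)$. The sign of any character is $-2$ times the sum of the values of the first periodic Bernoulli function at its exponents. So $\eps(\chi^{-1})=-\eps(\chi)$, and the distribution relation gives $\sum_k\eps_i(k)=\eps(\psi_i^p)$. For $i\neq j$, the sum of $\eps_i(k_i)\eps_j(k_j)$ over all~$p^2$ triples is therefore $\eps(\psi_i^p)\eps(\psi_j^p)$. Moreover,
\[
4n = \sum_{\text{admissible triples}}\Bigl(1+\sum_{i<j}\eps_i(k_i)\eps_j(k_j)\Bigr) \,.
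\]

Suppose that $\psi_1=1$ and that~$\psi_2^p$ is admissible. The admissible triples are those with $k_1\neq0$. The pairs $(i,j)=(1,2)$ and $(1,3)$ contribute~$0$. For the pair $(2,3)$, the sum over all triples is~$-1$, and the sum over those with $k_1=0$ is~$-p$. So $4n=p(p-1)+p-1=p^2-1$.

In the situation of~\eqref{part:positive}, the admissible triples are those with all $k_i\neq0$, and $\eps(\psi_i^p)=0$. So
\[
4n = (p-1)(p-2)-\sum_{i<j}\sum_{k\neq0}\eps_i(k)\eps_j(-k) \geq (p-1)(p-5) \,.
\]
If equality holds, then $\eps_1(k)=\eps_2(-k)=\eps_3(k)=\eps_1(-k)$ for all~$k$. This proves~\eqref{part:positive}. When all~$\psi_i$ are trivial, the same formula gives $4n=(p-1)(p-2)+3(p-1)=p^2-1$.
\end{proof}

\subsection{Prime power degree}

Let~$\cX$ have order~$p^r$. We choose~$\sigma$ and~$\tau$ to witness the independence in Proposition~\ref{prop:soule}. Since only characters of $p$-power order occur in this subsection, we pass from~$\Pi^{\ab}$ to its maximal pro-$p$ quotient, so that our measures become power series over~$\bZ_p$.

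\begin{prop}\label{prop:factorisation}
\leavevmode
\begin{enumerate}
\item\label{part:E} $E(X_1,X_2)$ is a unit multiple of $(X_1-X_2)(X_1-X_3)(X_2-X_3)$.
\item\label{part:A} Let $t_1,t_2,t_3$ be integers with sum zero which are distinct modulo~$p$. Then the power series $A_t\colon\chi\mapsto A(\chi^{t_1},\chi^{t_2})$ is a unit multiple of $(X-Y)(Y-Z)(Z-X)$.
\end{enumerate}
\end{prop}

\begin{proof}
By~\eqref{eq:even}, we can write $\phi_\sigma=c_1(\sigma)s+c_2(\sigma)s^2+\cdots$ as a power series in $s=X+X^{-1}-2$. We have $D^2\phi_\sigma(1)=2c_1(\sigma)$ and $D^4\phi_\sigma(1)=2c_1(\sigma)+24c_2(\sigma)$. So $c_1(\sigma)c_2(\tau)-c_2(\sigma)c_1(\tau)$ is a $p$-adic unit. The determinant in~\eqref{eq:determinant}, at $(S,T)=(X_1,X_2)$, is an alternating power series in the three quantities $s_i=X_i+X_i^{-1}-2$. Its quotient by the Vandermonde determinant has the unit just mentioned as its constant term. The first part follows, since
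\[
s_i-s_j=(X_i-X_j)(1-X_k) \quad\text{for } \{i,j,k\}=\{1,2,3\} \,.
\]

By Corollary~\ref{cor:hyperelliptic}, the series~$A_t$ is divisible by each of $X-Y$, $Y-Z$ and $Z-X$. These are non-associate primes in the factorial ring $\bZ_p[[X-1,Y-1]]$, so
\[
A_t=(X-Y)(Y-Z)(Z-X)\,U
\]
for some power series~$U$. Now set $Y=1$. By Theorem~\ref{thm:boundary}\eqref{part:column} and the first part, the left-hand side becomes a unit multiple of $\prod_{i<j}(X^{t_i}-X^{t_j})$, hence of $(X-1)^3$. The product $(X-Y)(Y-Z)(Z-X)$ also becomes a unit multiple of $(X-1)^3$. So $U|_{Y=1}$ is a unit, and hence so is~$U$.
\end{proof}

Let~$\chi$ be a generator of~$\cX$. Since~$\cX$ is not special, $\chi$ is admissible and its values on $x,y,z$ are distinct. So
\begin{equation}\label{eq:nonvanishing}
A(\chi^{t_1},\chi^{t_2})\neq0 \quad\text{whenever $t_1,t_2,t_3$ are distinct modulo~$p$.}
\end{equation}
By minimality, either $r=1$ or~$\chi^p$ is a non-trivial element of some~$\cH_g$ or~$\cR_g$. We treat these possibilities in turn.

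\subsubsection*{The case $r=1$}
By Lemma~\ref{lem:count}\eqref{part:exact} there are $(p^2-1)/4$ extremal triples in~$\cX$, and at most $3(p-1)$ of them have a repeated entry. If $p\geq13$, then~\eqref{eq:nonvanishing} applies to one of the others. There are $p+1$ groups of characters of order~$p$, of which six are special. So the case $p=5$ does not arise. For $p=7$ and $p=11$, the remaining two, respectively six, groups are obtained by permutation from the one generated by the character with exponents $\frac17(1,2,4)$, respectively $\frac1{11}(1,2,8)$. There we get extremal triples by taking $(t_1,t_2,t_3)=(1,2,4)$, respectively $(1,3,7)$.

\subsubsection*{The case $r\geq2$ and $\chi^p\in\cH_g$}
A non-trivial element of~$\cH_g$ of odd order is admissible. So Lemma~\ref{lem:count}\eqref{part:exact} applies to $u=\chi^{p^{r-1}}$ and the triple $(1,\chi,\chi^{-1})$. It produces an extremal triple $(\chi^{t_1},\chi^{t_2},\chi^{t_3})$ with $(t_1,t_2,t_3)\equiv(0,1,-1)$ modulo~$p$, and~\eqref{eq:nonvanishing} applies.

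\subsubsection*{The case $r\geq2$ and $\chi^p\in\cR_g$}
We may take $g=y$. Then~$\chi(y)$ has order~$p$ and~$\chi(x)$ has order~$p^r$, and we may choose the generator~$\chi$ so that $\chi(y)=\zeta_p$. Multiplying a character by powers of $u=\chi^{p^{r-1}}$ shifts its first exponent by arbitrary multiples of~$1/p$ and leaves the second unchanged. So there is a triple with $\chi_1,\chi_2\in\chi\langle u\rangle$ and $\chi_3\in\chi^{-2}\langle u\rangle$ whose first exponents satisfy
\[
\tfrac1p<\alpha_1<\tfrac2p \,, \qquad 0<\alpha_3<\tfrac1p \,, \qquad \alpha_2=1-\alpha_1-\alpha_3 \,.
\]
The second exponents are $\beta_1=\beta_2=1/p$ and $\beta_3=1-2/p$. Thus $\alpha_i+\beta_i<1$ for each~$i$, and the triple is extremal. Moreover $\alpha_2>1-3/p\geq2/p>\alpha_1$.

On the locus $Y_1=Y_2$, antisymmetry gives $A=(X_1-X_2)A'$ for some power series~$A'$. By Theorem~\ref{thm:boundary}\eqref{part:column} and Proposition~\ref{prop:factorisation}\eqref{part:E}, $A'$ is congruent modulo $Y_1-1$ to a unit multiple of $(X_1-X_3)(X_2-X_3)$. At our triple, $X_1/X_3$ and $X_2/X_3$ are primitive $p^r$th roots of unity, so this product has valuation~$2$ in $\bZ_p[\mu_{p^r}]$. But $Y_1-1$ has valuation $p^{r-1}>2$. Hence $A'\neq0$ there, and $A(\chi_1,\chi_2)\neq0$ because $\alpha_1\neq\alpha_2$.

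\subsection{Products of two primes}

Finally, let~$\cX$ be generated by characters~$u$ and~$\psi$ of distinct prime orders~$p$ and~$q$. They lie in two different groups among the~$\cR_g$ and~$\cH_g$. We are free to decide which of the primes is called~$p$. If one of the two characters has order~$\geq7$ and lies in some~$\cR_g$, we call that one~$\psi$. After permuting $0,1,\infty$, we are then in one of the three cases below. In each of them we put $\xi=\psi(x)$, a primitive $q$th root of unity.

\subsubsection*{The case $\psi\in\cR_y$ and $q\geq7$}
Take $(t_1,t_2,t_3)$ as in Proposition~\ref{prop:weight_one}\eqref{part:triangle}. For suitable~$\sigma$ and~$\tau$, the determinant in~\eqref{eq:determinant} is a unit at $(\xi^{t_1},\xi^{t_2})$. By Theorem~\ref{thm:boundary}\eqref{part:column},
\[
A(\psi^{t_1}u^{k_1},\psi^{t_2}u^{k_2}) \equiv -E(\xi^{t_1},\xi^{t_2}) \not\equiv 0 \pmod\fm
\]
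for all~$k_1$ and~$k_2$. So we only need an extremal triple of the form $(\psi^{t_i}u^{k_i})_i$, and we may first rescale $(t_1,t_2,t_3)$ as we please.

Suppose that~$u$ lies in some~$\cH_g$, so that it is admissible. If $p\geq7$, then Lemma~\ref{lem:count}\eqref{part:positive} provides the triple. If $p=5$, we rescale so that $\psi^{t_1}(x)=\zeta_q$. As $1/q<1/5$, we then have $\eps(\psi^{t_1}u^k)=\eps(u^k)$ for all~$k$. This is a non-zero odd function of~$k$, so the lemma again provides the triple.

Otherwise we may assume that $u\in\cR_x$. Let~$\alpha_i$ be the first exponent of~$\psi^{t_i}$. After a change of sign we have $\alpha_1+\alpha_2+\alpha_3=1$. If two of the~$\alpha_i$ have sum at most~$1/5$, we double the~$t_i$ repeatedly until that sum lies in $(1/5,2/5]$. We have now arranged that every $\alpha_i<4/5$. The integers $\lfloor p(1-\alpha_i)\rfloor$ are thus positive, and their sum exceeds $2p-3\geq p$. So there are integers~$l_i$ with sum~$p$ such that $1\leq l_i<p(1-\alpha_i)$. The characters with first exponents~$\alpha_i$ and second exponents~$l_i/p$ form the triple we want.

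\subsubsection*{The case $\psi\in\cR_y$, $q=5$ and $u\in\cH_g$}
Here $p\geq7$. Lemma~\ref{lem:count}\eqref{part:positive} gives an extremal triple $(u^{k_1},\psi u^{k_2},\psi^{-1}u^{k_3})$, at which~$A$ is congruent to $-E(1,\xi)$ modulo~$\fm$. Differentiating~\eqref{eq:determinant} with respect to~$S$ at $S=1$ gives
\[
(\xi-1)^2E(1,\xi) = \phi_\sigma(\xi)\,D\phi_\tau(\xi)-\phi_\tau(\xi)\,D\phi_\sigma(\xi) \,.
\]
By Proposition~\ref{prop:weight_two}, this is a unit for suitable~$\sigma$ and~$\tau$.

\subsubsection*{The case $\psi\in\cH_z$ and $u\in\cH_g$ with $g\neq z$}
In this case we let~$p$ be the smaller of the two primes. By Corollary~\ref{cor:hyperelliptic} we can write
\[
A = (X_1-Y_1)A_1+(X_2-Y_2)A_2
\]
with $A_1,A_2\in\Lambda_2$. Theorem~\ref{thm:boundary}\eqref{part:row} says that $(X-Y)A_2(1,\cdot)=E(X,Y)$. Differentiating~\eqref{eq:determinant} with respect to~$S$ at $S=T=\xi$, we obtain
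\[
\xi(\xi-1)^2(\xi^2-1)\,A_2(1,\psi) = \det\begin{pmatrix}0&D\phi_\sigma(\xi)&D\phi_\tau(\xi)\\1&\phi_\sigma(\xi)&\phi_\tau(\xi)\\1&\phi_\sigma(\xi^2)&\phi_\tau(\xi^2)\end{pmatrix} .
\]
By Proposition~\ref{prop:weight_two}, we can choose~$\sigma$ and~$\tau$ so that $A_2(1,\psi)$ is a unit.

The number $\varpi=u(x)-u(y)$ is non-zero, and $u(x)^k-u(y)^k\equiv k\varpi$ modulo~$\varpi\fm$. Hence
\[
\varpi^{-1}A(u^{k_1},\psi u^{k_2}) \equiv k_1A_1(1,\psi)+k_2\,\xi A_2(1,\psi) \pmod\fm \,.
\]
For each~$k_1$, the right-hand side vanishes for at most one $k_2\in\bF_p$. So~$A$ vanishes at no more than $p-1$ of the admissible triples $(u^{k_1},\psi u^{k_2},\psi^{-1}u^{k_3})$. By Lemma~\ref{lem:count}\eqref{part:exact}, the number of extremal ones is $(p^2-1)/4>p-1$, so~$A$ is non-zero at one of them.

\medskip

In every case we have found an extremal triple in~$\cX$ at which a Ceresa measure does not vanish. By Proposition~\ref{prop:criterion}, this proves Theorem~\ref{thm:main}. Theorem~\ref{thm:any_degree} follows by applying Theorem~\ref{thm:main} to the quotient $C^{N'}_{a,b}$ of~$C^N_{a,b}$. \qed

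\end{document}
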